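\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thmi}{Theorem}
\newtheorem{cori}{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}

\def\CC{\mathbb C}\def\RR{\mathbb R}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}\def\NN{\mathbb N}\def\HH{\mathbb H}
\def\N{\mathcal N}\def\U{\mathcal U}\def\O{\mathcal O}\def\L{\mathcal L}\def\H{\mathcal H}
\def\M{\mathcal M}\def\D{\mathcal D}\def\V{\mathcal V}\def\A{\mathcal A}\def\I{\mathcal I}
\def\E{\mathcal E}\def\F{\mathcal F}
\def\dbar{\overline\partial}
\def\Gr{\operatorname{Gr}}\def\DR{\operatorname{DR}}\def\Ran{\operatorname{Ran}}
\def\Ker{\operatorname{Ker}}\def\tr{\operatorname{tr}}\def\Hom{\mathcal Hom}\def\Db{\mathcal Db}

\title[Mixed Hodge structures on $l^2$-cohomology]{Mixed Hodge structures on $l^{2}$-cohomology: arbitrary coverings and Hodge module coefficients.}
\author{Claude}
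\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $l^2$-cohomology of any Galois covering of any complex algebraic variety is shown to carry a functorial mixed Hodge structure over the algebra of affiliated operators. The covering may be infinitely ramified at infinity.

For coverings of a compact K\"ahler manifold, we also allow coefficients in a mixed Hodge module. This proves a conjecture of Eyssidieux.
\end{abstract}

\maketitle

\section{introduction.}

\subsection{}
Let $p:\tilde U\to U$ be a Galois covering with countable group $G$. The square summable functions on the fibres of $p$ form a local system $L_p$ with fibre $l^2(G)$. Its cohomology groups $H^k(U,L_p)$ are the $l^2$-cohomology groups of the covering. They are modules over the von Neumann algebra $\N$ of $G$, and they are usually not Hausdorff. Let $\U$ be the algebra of operators affiliated to $\N$, and put $M_\U=\U\otimes_\N M$. This localisation removes the non-Hausdorff part and keeps the $l^2$-Betti numbers.

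Dingoyan \cite{Din} constructed a mixed Hodge structure on $H^k(U,L_p)_\U$ when $U$ is the complement of a normal crossing divisor in a compact K\"ahler manifold $X$ and \emph{$p$ is the restriction of an unramified covering of $X$}. This hypothesis already excludes the universal covering of $\CC\setminus\{0,1\}$.

\subsection{}
Eyssidieux \cite{Eys} defined the $l^2$-cohomology of a covering of $X$ with coefficients in a mixed Hodge module, and conjectured that it carries a mixed Hodge structure over $\U$ \cite[Conjecture 3]{Eys}. He proved this for variations of Hodge structure on closed submanifolds, and for the extensions $Rj_*$ and $j_!$ from $U$ of a variation that is smooth on all of $X$. He also raised the question of singular projective varieties. Jean \cite{Jea} proved the conjecture for polarized Hodge modules on curves. He also treated variations on open curves, for coverings whose ramification at the punctures is finite.

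We remove Dingoyan's hypothesis, and we prove the conjecture in every dimension.

\subsection{}
Our results hold for \emph{Hilbert local systems} (\ref{localsystems}), of which $L_p$ is the main example. Let $D=\bigcup D_i$ be a simple normal crossing divisor. For a set $J$ of indices, put $D_J=\bigcap_{i\in J}D_i$, with $D_\emptyset=X$, and let $j_J:D_J^\circ\to D_J$ be the inclusion of the open stratum. The vectors of $L$ fixed by the monodromies around the $D_i$, $i\in J$, form a local system $L_J$ on $D_J^\circ$.

\begin{thmi}\label{T1}
Let $X$ be a compact K\"ahler manifold and $U=X\setminus D$. Let $L$ be any Hilbert local system on $U$, and let $\L$ be its canonical extension to $X$ (\ref{local}).
\begin{enumerate}
\item[1)] $H^k(U,L)_\U\simeq \HH^k(X,\Omega^\bullet_X(\log D)\otimes\L)_\U$.
\item[2)] $H^k(D_J,j_{J*}L_J)_\U$ carries a pure Hodge structure of weight $k$.
\item[3)] The weight spectral sequence
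$$E_1^{-l,k+l}=\bigoplus_{|J|=l}H^{k-l}(D_J,j_{J*}L_J)_\U(-l)\ \Rightarrow\ H^k(U,L)_\U$$
degenerates at $E_2$. The Hodge spectral sequence, whose first page consists of the $H^q(X,\Omega_X^p(\log D)\otimes\L)_\U$, degenerates at $E_1$.
\item[4)] The resulting filtrations define a mixed Hodge structure on $H^k(U,L)_\U$.
\end{enumerate}
\end{thmi}

If $L=L_p$ and $p$ extends over $X$, this is Theorem 2 of \cite{Din} for the torsion theory defined by $\U$. In general $L_J$ vanishes unless the loops around the $D_i$, $i\in J$, have finite order in $G$, because an infinite subgroup fixes no nonzero vector of $l^2(G)$. Hence:

\begin{cori}\label{C1}
If the loop around each $D_i$ has infinite order in $G$, then $H^k(U,L_p)_\U$ is pure of weight $k$.
\end{cori}

\begin{thmi}\label{T2}
Let $U$ be any complex algebraic variety and $L$ any Hilbert local system on $U$. Then $H^k(U,L)_\U$ has a canonical mixed Hodge structure. For every morphism $f:U'\to U$, the map $H^k(U,L)_\U\to H^k(U',f^*L)_\U$ is a morphism of mixed Hodge structures. For $U$ smooth and quasi-projective, the structure is that of Theorem \ref{T1}.
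\end{thmi}

\subsection{}
Now let $L$ be defined on all of $X$. Let $M=(\M,F,W,P)$ be a mixed Hodge module with polarizable graded pieces, where $P$ is the underlying rational perverse sheaf. Its $l^2$-cohomology $H^k_{(2)}(M)$ is the hypercohomology of the de Rham complex of $\M$ twisted by $L$ (\ref{twist}).

\begin{thmi}\label{T3}
Let $X$ be a K\"ahler manifold, and assume that $M$ has compact support. Then $H^k_{(2)}(M)\simeq\HH^k(X,P\otimes L)$, and the following hold.
\begin{enumerate}
\item[1)] If $M$ is pure of weight $l$, then $H^k_{(2)}(M)_\U$ is a pure Hodge structure of weight $k+l$ for Saito's filtration $F$. The Hodge spectral sequence degenerates at $E_1$ already over $\N$.
\item[2)] In general, after tensoring with $\U$, the weight spectral sequence degenerates at $E_2$ and the Hodge spectral sequence at $E_1$. The module $H^k_{(2)}(M)_\U$ is a mixed Hodge structure, in which $W_{k+l}$ is the image of $H^k_{(2)}(W_lM)_\U$.
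\item[3)] Suppose that $M$ is pure with strict support of dimension $d$. Then each Hodge type of $H^k_{(2)}(M)_\U$ is $(r+a,s+b)$, where $(r,s)$ is a Hodge type of the generic variation, $0\le a,b\le d$ and $a+b=d+k$.
\end{enumerate}
\end{thmi}

For $L=L_p$ this is Eyssidieux's conjecture. The degeneration over $\N$ sharpens \cite[Theorem 1]{Din} even for constant coefficients. The Hodge decomposition itself does need the localisation (\ref{elliptic}).

\subsection{}
The logarithmic complex used for Theorem \ref{T1} is modelled on Timmerscheidt's complex for unitary local systems of finite rank \cite{Tim}. The new difficulty is that the residues have continuous spectrum down to $0$, so that logarithmic forms need not be square integrable. We cut out the spectrum in $(0,\epsilon)$, and show that this changes cohomology by modules of arbitrarily small von Neumann dimension.

Theorem \ref{T3} requires a comparison between Saito's filtration and square integrable forms. Without the twist by $L$, such a comparison was announced by Kashiwara and Kawai \cite{KK2} and proved by Mochizuki \cite{Moc}. Both \cite{Eys} and \cite{Jea} expected it to lead to the conjecture. We need maps that are linear over holomorphic forms, so that they can be twisted, and we construct them directly. As in \cite{CKS2,KK,KK2,Moc}, the construction rests on weight truncations and on the purity theorem. We then use duality to obtain a retraction, which takes the place of an $L^2$ Dolbeault lemma.

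We do not prove the common generalisation of Theorems \ref{T2} and \ref{T3}, in which the covering is ramified at infinity and the coefficients are also an arbitrary Hodge module.

\section{preliminaries.}

\subsection{Hodge structures over $\U$.}\label{formal}
We use the following facts from \cite[Chap.\ 6 and 8]{Luc}. The ring $\U$ is the Ore localisation of $\N$ at its injective elements, so $M\mapsto M_\U$ is exact. Call $M$ \emph{torsion} if $M_\U=0$. There is an additive dimension function on all $\N$-modules, which is unchanged by localisation. Call a $\U$-module \emph{finite} if it is finitely generated and projective. Finite modules are stable under kernels, cokernels and extensions, and a finite module of dimension $0$ is zero. If $H$ is a finitely generated Hilbert module, then $H_\U$ is finite, and injective endomorphisms of $H$ become invertible on $H_\U$.

Complex conjugation on $l^2(G)$ gives real structures on $\N$ and $\U$. A \emph{mixed Hodge structure} is a finite $\U$-module with a compatible conjugation, a real filtration $W$ and a filtration $F$. Both filtrations are by finite submodules, and $F$, $\bar F$ are $l$-opposed on $\Gr^W_l$.

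Deligne's linear algebra applies to these objects (\cite[\S1]{Del2}, \cite[\S7.2 and 8.1.9]{Del3}, \cite[\S2]{Din}). They form an abelian category. Moreover, let $(K,W,F)$ be a biregularly bifiltered complex whose weight spectral sequence and its abutment have a real structure. Suppose that each $\Gr^W_lK$ has a differential strict for $F$, and that $H^k(\Gr^W_lK)$ is pure of weight $k+l$. Then the spectral sequences of $W$ and $F$ degenerate at $E_2$ and $E_1$ respectively, and $(H^k(K),W[k],F)$ is a mixed Hodge structure.

Since $\U$ is a filtered colimit of finitely generated free $\N$-modules, localisation commutes with sheaf cohomology on compact spaces. A morphism of complexes of sheaves that becomes a quasi-isomorphism after localisation will be called a \emph{$\U$-quasi-isomorphism}.

\subsection{A lemma on non-closed ranges.}
The second case of the next lemma is in \cite[\S2]{Din}. The first case spares us any Fredholm estimate at infinity.

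\begin{lemma}\label{range}
Let $T$ be a closed densely defined $\N$-linear operator between Hilbert modules. Let $H=\overline{\Ran T}$, and let $e_t$ be the spectral projection of $|T^*|$ for $(0,t]$. If $\dim H/\Ran T<\infty$, or if $\dim e_tH<\infty$ for some $t>0$, then $H/\Ran T$ is torsion.
\end{lemma}

\begin{proof}
We may replace $T$ by $|T^*|$ acting on $H$. For $\eta\in H$, let $s(\eta)$ be the smallest projection of $\N$ that fixes $\eta$. Then $\overline{\N\eta}\simeq l^2(G)s(\eta)$. Fix $\xi\in H$. As $t\to0$, the projections $s(e_t\xi)$ decrease to a projection $s$.

Suppose that $s=0$. The projections $q_k=1-s(e_{1/k}\xi)$ increase to $1$, and $q_k\xi\in\Ran T$. If $c_k>0$ decreases fast enough, then $r=\sum c_kq_k$ is injective and $r\xi\in\Ran T$. So the class of $\xi$ is torsion.

Suppose that $s\ne0$. Choose inductively $t_1>t_2>\cdots$ with $t_j\le4^{-j}$, such that $f_j=e_{t_j}-e_{t_{j+1}}$ satisfies
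$$\tr\big(s(e_{t_j}\xi)-s(f_j\xi)\big)<2^{-j}\tr s .$$
Then $q=s\wedge\bigwedge_js(f_j\xi)$ is nonzero, and there are isometric embeddings $u_j:l^2(G)q\to f_jH$. In particular every $e_tH$ has infinite dimension.

Take disjoint infinite subsets $S_1,\dots,S_m$ of $\NN$, and put $\xi_a=\sum_{j\in S_a}2^{-j}u_j(q)$. Suppose that $\sum x_a\xi_a=T\eta$ with $x_a\in\N q$. Applying $u_j^*$ gives $2^{-j}\|x_a\|_2\le4^{-j}\|\eta\|$ for all $j\in S_a$, so $x_a=0$. Thus $(\N q)^m$ embeds in $H/\Ran T$ for every $m$, and both hypotheses fail.
\end{proof}

\subsection{Hilbert bundles and local systems.}\label{localsystems}
A \emph{Hilbert local system} is a local system whose fibre is a finitely generated Hilbert module, whose monodromy is unitary and $\N$-linear, and which has a flat antiunitary conjugation compatible with that of $\N$. The conjugation gives a flat symmetric bilinear form $(\ ,\ )$. On an algebraic variety, or on the complement of $D$ in a compact manifold, its cohomology is computed by a finite complex of finitely generated Hilbert modules. On a compact space the same holds after tensoring with a constructible complex. These cohomology groups therefore have finite localisations.

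A \emph{Hilbert bundle} on a complex manifold has fibres of the same kind, and norm-holomorphic $\N$-linear transition functions. The Dolbeault lemma holds for smooth, square integrable or distributional forms with values in such a bundle, with the usual proof by the Cauchy kernel. Duals are made into left modules by the trace preserving map $x\mapsto\bar x^*$. We write $\bar H^q$ for reduced Dolbeault cohomology.

\begin{lemma}\label{serre}
Let $\E$ be a Hilbert bundle on a compact complex manifold $Z$ of dimension $n$. Then $\bar H^q(Z,\E)$ is a finitely generated Hilbert module, and $H^q(Z,\E)_\U=\bar H^q(Z,\E)_\U$. Integration identifies $\bar H^q(Z,\E)$ with the dual of $\bar H^{n-q}(Z,\Omega^n\otimes\E^\vee)$.
\end{lemma}

\begin{proof}
Choose smooth metrics compatible with $\N$. The Laplacian has scalar principal symbol, so the elliptic estimates hold as in finite rank. Hence on its spectral subspace $R$ for $[0,1]$, the evaluation maps $ev_x$ are uniformly bounded. Since $\mathrm{id}_R=\int ev_x^*ev_x$, we get $\dim R=\int\tr(ev_x\,ev_x^*)<\infty$. The same formula gives $\dim zR\le C\tr z$ for every central projection $z$, so $R$ is finitely generated. Lemma \ref{range} gives the second assertion, and the Hodge star gives the third.
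\end{proof}

\subsection{Complete K\"ahler manifolds.}
On a complete K\"ahler manifold, let $V$ be a real polarized variation of Hodge structure of weight $w$, and let $L$ be a Hilbert local system. Let $A^\bullet$ be the complex of $V\otimes L$-valued forms $u$ such that $u$ and $\nabla u$ are square integrable. Forms are bigraded by the sum of their own type and the Hodge type of their values. This defines a filtration $F$ on $A^\bullet$. Let $\H^k$ be the space of square integrable harmonic $k$-forms.

\begin{lemma}\label{harmonic}
\begin{enumerate}
\item[1)] $\H^k=\bigoplus_{p+q=w+k}\H^{p,q}$ and $\overline{\H^{p,q}}=\H^{q,p}$. The harmonic projection is a real filtered morphism $(A^\bullet,\nabla)\to(\H^\bullet,0)$.
\item[2)] The differential of $A^\bullet$ is strict for $F$.
\item[3)] If $\dim H^k(A^\bullet)<\infty$, then $H^k(A^\bullet)_\U\to\H^k_\U$ is a filtered isomorphism.
\end{enumerate}
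\end{lemma}

\begin{proof}
Write $\nabla=\nabla'+\nabla''$, with summands of types $(1,0)$ and $(0,1)$. Deligne's K\"ahler identities \cite[\S2]{Zuc} are local, so they are unaffected by $L$. They give
$$\Delta=2(\nabla\nabla''^*+\nabla''^*\nabla),$$
and show that $\Delta$ preserves types and commutes with $\nabla$ and $\nabla''^*$. By completeness $\Delta$ is essentially self-adjoint. This gives 1).

Let $x=\nabla u\in F^p$. On $\H^\perp$ the operators $\Delta^{-1/2}\nabla$ and $\nabla''^*\Delta^{-1/2}$ are bounded, and the second one preserves $F$. So $\Delta^{-1/2}x$ is square integrable and lies in $F^p$, and the same is true of $u'=2\nabla''^*\Delta^{-1}x$. The displayed identity gives $\nabla u'=x$ on each spectral subspace for $[1/t,t]$. Since $\nabla$ is closed, $\nabla u'=x$. This proves 2).

Finally $H^k(A^\bullet)=\H^k\oplus\overline{\Ran\nabla}/\Ran\nabla$, so 3) follows from 1) and Lemma \ref{range}.
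\end{proof}

On the complement of $D$ in a compact K\"ahler manifold we always use a K\"ahler metric of Poincar\'e type \cite[\S3]{Zuc}. It is complete and has finite volume. Smooth forms on the compact manifold are bounded for it, and $|dz_i/z_i|$ is comparable to $|\log|z_i||$ along $D_i$. The forms $u$ such that $u$ and $\nabla u$ are locally square integrable, up to $D$, form a complex of sheaves $\A_L^\bullet$ on the compact manifold. Each $F^p\A_L^k$ is fine, and the global sections of $\A_L^\bullet$ are $A^\bullet$.

\section{Coverings ramified along a normal crossing divisor.}

We keep the notation of Theorem \ref{T1}, with $n=\dim X$ and $j:U\to X$ the inclusion.

\subsection{Local setting.}\label{local}
Take a chart in which $D=\{z_1\cdots z_r=0\}$, and let $H$ be the module of multivalued flat sections of $L$. Write the commuting monodromies as $T_i=\exp(-2\pi\sqrt{-1}R_i)$, where $R_i$ is self-adjoint with spectral measure carried by $[0,1)$. Put $R_i=0$ for $i>r$. For $h\in H$, the section $z^Rh=\exp(\sum R_i\log z_i)h$ is single valued. These sections trivialise a Hilbert bundle $\L$ on $X$, the \emph{canonical extension}. A change of chart multiplies them by bounded invertible holomorphic operators.

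Let $K^\bullet=\Omega^\bullet_X(\log D)\otimes\L$, and let $F$ be the stupid filtration. A germ of $K^\bullet$ at the origin is a convergent series
$$\sum_{m\in\NN^n}\sum_I z^{m+R}\,h_{m,I}\,\frac{dz_I}{z_I}$$
with no pole along $z_i=0$ for $i>r$. On the terms of exponent $m$, the differential is $\sum_i(m_i+R_i)\frac{dz_i}{z_i}\wedge$.

A bounded Borel function of $T_i$ is a flat endomorphism of $L$ near $D_i$, independent of the chart, and it acts on $\L$. In particular we can project $\L|_{D_J}$ onto $\bigcap_{i\in J}\Ker R_i$, which is the canonical extension of $L_J$. Let $W_lK^\bullet$ consist of the forms whose residue along $D_J$ has zero projection whenever $|J|=l+1$. Put $E^\bullet=E^\bullet(X,L)=W_0K^\bullet$.

Decompose $H=\bigoplus H_S$ over the subsets $S$ of $\{1,\dots,r\}$, where on $H_S$ the operator $R_i$ is zero for $i\in S$ and injective for the other $i\le r$. On $H_S$, the filtration $W$ counts the poles along the $D_i$ with $i\in S$. Hence
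$$E^p=\bigoplus_S\Omega^p_X\Big(\log\sum_{i\le r,\ i\notin S}D_i\Big)\otimes z^R\O(H_S)$$
is a Hilbert bundle. Taking residues gives an isomorphism
\begin{equation}\label{res}
\Gr^W_lK^\bullet\simeq\bigoplus_{|J|=l}E^\bullet(D_J,L_J)[-l],
\end{equation}
which shifts $F$ by $l$.

The bilinear form pairs the spectral value $\alpha\ne0$ of $R_i$ with $1-\alpha$. On $H_S$ we therefore have $(z^Rh,z^Rh')=(h,h')\prod_{i\le r,\,i\notin S}z_i$. It follows that the wedge product is a perfect pairing
\begin{equation}\label{pairing}
E^p\times E^{n-p}\to\Omega^n_X .
\end{equation}

Given $\epsilon=(\epsilon_i)$ with $0\le\epsilon_i<1$, let $P_i$ be the spectral projection of $R_i$ for $(0,\epsilon_i)$. Let $E^p_\epsilon\subset E^p$ consist of the sections $u$ such that $P_iu\in z_iE^p$ near $D_i$, for all $i$. Locally it is obtained by multiplying the range of each $P_i$ by $z_i$. So $E_\epsilon^\bullet$ is a subcomplex of Hilbert bundles, stable under wedge product with holomorphic forms, and $E_0^\bullet=E^\bullet$.

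\begin{lemma}\label{poincare}
\begin{enumerate}
\item[1)] The maps $j_*L\to E^\bullet_\epsilon$ and $K^\bullet\to Rj_*L$ are $\U$-quasi-isomorphisms.
\item[2)] With $\tau$ the canonical filtration, $(K^\bullet,\tau)\to(K^\bullet,W)$ is a filtered $\U$-quasi-isomorphism.
\item[3)] The resulting isomorphism $(R^lj_*L)_\U\simeq\bigoplus_{|J|=l}(j_{J*}L_J)_\U$ is real up to the factor $(2\pi\sqrt{-1})^l$.
\end{enumerate}
\end{lemma}

\begin{proof}
We represent $Rj_*L$ by the direct image of the complex of smooth $L$-valued forms, and compute stalks at the origin. For $m\ne0$, let $i$ be the first index with $m_i\ge1$. Contraction with $z_i\partial_i$, followed by $(m_i+R_i)^{-1}$, is a contracting homotopy on the terms of exponent $m$. Since $\|(m_i+R_i)^{-1}\|\le1$, it preserves convergence. It also preserves $E^\bullet_\epsilon$. So only the terms with $m=0$ matter.

On $H_S$ with $S\ne\{1,\dots,r\}$, these terms form a Koszul complex in which one operator $R_i$ is injective. Its cohomology is torsion. The stalk of $Rj_*L$ is the Koszul complex of the $T_i-1$, which on $H_S$ has torsion cohomology for the same reason.

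On the remaining summand $L$ is constant. There $E^\bullet_\epsilon$ has cohomology $H_S$ in degree $0$, while $K^\bullet$ and $Rj_*L$ both have cohomology $H_S\otimes\Lambda^\bullet(dz_1/z_1,\dots,dz_r/z_r)$. This proves 1).

By 1) and (\ref{res}), the localisation of $\Gr^W_lK^\bullet$ has cohomology only in degree $l$. This gives 2). Assertion 3) is checked on stalks. Only the constant summand contributes, and there it is the Cauchy formula.
\end{proof}

\subsection{The pure part.}

\begin{lemma}\label{small}
For every $\delta>0$ there is an $\epsilon$, with all $\epsilon_i>0$, such that $\dim H^q(X,E^p/E^p_\epsilon)\le\delta$ for all $p$ and $q$.
\end{lemma}

\begin{proof}
We choose the $\epsilon_i$ one at a time. Suppose that $\epsilon_i=0$, and let $\epsilon'$ be obtained by replacing $\epsilon_i$ by $t$. Then $E^p_\epsilon/E^p_{\epsilon'}$ is the image of the idempotent $P_{i,t}=1_{(0,t)}(R_i)$ on the Hilbert bundle $E^p_\epsilon|_{D_i}$, and this bundle does not depend on $t$.

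As $t\to0$, these idempotents decrease, stay uniformly bounded, and tend strongly to $0$. The same holds for their action on $\bar H^q(D_i,E^p_\epsilon|_{D_i})$, which has finite dimension. Their ranges there are decreasing closed submodules with zero intersection, so the dimensions of these ranges tend to $0$. By Lemma \ref{serre}, $\dim H^q(X,E^p_\epsilon/E^p_{\epsilon'})\to0$. We conclude by additivity.
\end{proof}

\begin{proposition}\label{pure}
The spectral sequence $H^q(X,E^p)_\U\Rightarrow H^{p+q}(X,j_*L)_\U$ degenerates at $E_1$. It defines a pure Hodge structure of weight $k$ on $H^k(X,j_*L)_\U$.
\end{proposition}

\begin{proof}
Put $h^{p,q}=\dim H^q(X,E^p)$ and $b_k=\dim H^k(X,j_*L)$. Fix $\delta$, and take $\epsilon$ as in Lemma \ref{small}. Below, $O(\delta)$ denotes a quantity bounded by $\delta$ times a constant that depends only on $n$.

\smallskip
\emph{1) A map to harmonic forms.} In a section of $E_\epsilon^p$, each factor $dz_i/z_i$ comes with a factor $z_i$ or with an operator of norm at most $|z_i|^{\epsilon_i}$. So smooth $(0,q)$-forms on $X$ with values in $E^p_\epsilon$ are bounded for the Poincar\'e metric. The Dolbeault resolution of $E_\epsilon^\bullet$ thus maps to $\A_L^\bullet$, compatibly with $F$. Composing with the harmonic projection, we get a filtered morphism from its global sections to $(\H^\bullet,0)$. On the first pages it induces maps
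$$\varphi^{p,q}:H^q(X,E^p_\epsilon)\to\H^{p,q}.$$

\emph{2) The kernel of $\varphi^{p,q}$ has dimension at most $2\delta$.} Let $u$ represent a class in the kernel. By completeness, $u$ is an $L^2$-limit of forms $\dbar w$ with $w$ compactly supported in $U$. Hence $\int(u\wedge v)=0$ for every $\dbar$-closed $(0,n-q)$-form $v$ with values in $E^{n-p}_\epsilon$.

The classes of such $v$ span a submodule of $\bar H^{n-q}(X,E^{n-p})$ whose closure has codimension at most $\delta$. By (\ref{pairing}) and Lemma \ref{serre}, its annihilator in $\bar H^q(X,E^p)$ has dimension at most $\delta$. The kernel of $H^q(X,E^p_\epsilon)\to\bar H^q(X,E^p)$ also has dimension at most $\delta$. This proves the claim.

\smallskip
\emph{3) Degeneration.} The spectral sequence of $(\H^\bullet,0)$ has zero differentials. So in the spectral sequence of $E_\epsilon^\bullet$, the module of boundaries $B_\infty^{p,q}\subset E_1^{p,q}$ lies in $\Ker\varphi^{p,q}$. The images of all differentials therefore have total dimension $O(\delta)$. By Lemmas \ref{poincare} and \ref{small},
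$$\sum_{p+q=k}h^{p,q}=b_k+O(\delta).$$
Letting $\delta\to0$ gives equality. So the differentials of the localised spectral sequence of $E^\bullet$ have images of dimension $0$. These images are finite modules, hence zero.

\smallskip
\emph{4) Opposedness.} The inclusion $j_*L\to\A_L^\bullet$ induces a real map $\varphi:H^k(X,j_*L)_\U\to\H^k_\U$. It is independent of $\epsilon$, and it is the map on abutments in step 1). By step 2) its kernel has dimension $O(\delta)$ for every $\delta$. Thus $\varphi$ is injective.

Let $F_\epsilon\subset F$ be the filtrations defined by $E^\bullet_\epsilon$ and $E^\bullet$ on $H^k(X,j_*L)_\U$. Since $\varphi(F_\epsilon^p)\subset F^p\H^k_\U$, we have $F^p_\epsilon\cap\bar F_\epsilon^{k+1-p}=0$. By Lemma \ref{small}, $\dim F^p/F^p_\epsilon=O(\delta)$. Hence $F^p\cap\bar F^{k+1-p}=0$. Writing $f_k^p=\dim F^p$, we get
$$f_k^p+f_k^{k+1-p}\le b_k .$$
Duality gives $h^{p,q}=h^{n-p,n-q}$. With step 3), this yields $b_{2n-k}=b_k$ and $f^{n+1-p}_{2n-k}=b_k-f_k^p$. The displayed inequality in degree $2n-k$ is therefore the reverse of the one in degree $k$. So equality holds, and $F^p\oplus\bar F^{k+1-p}$ is the whole module.
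\end{proof}

\subsection{Global setting.}
\begin{proof}[Proof of Theorem \ref{T1}]
Assertion 1) is in Lemma \ref{poincare}. Assertion 2) is Proposition \ref{pure}, applied to the components of $D_J$. By Lemma \ref{poincare}, the diagram
\begin{equation}\label{comparison}
(Rj_*L,\tau)\leftarrow(K^\bullet,\tau)\to(K^\bullet,W)
\end{equation}
gives a real structure on the localised weight spectral sequence and on its abutment. By (\ref{res}) and Proposition \ref{pure}, the complex $R\Gamma(X,\Gr^W_lK^\bullet)_\U$ is strict for $F$, and its $k$-th cohomology is pure of weight $(k-l)+2l=k+l$. So \ref{formal} applies and gives 3) and 4).
\end{proof}

\subsection{Algebraic varieties.}

\begin{lemma}\label{pullback}
Let $f:(X',D')\to(X,D)$ be a holomorphic map with $f(X'\setminus D')\subset X\setminus D$. Pull-back of forms maps $K^\bullet$ to the complex $K'^\bullet$ of $f^*L$. It respects $F$, $W$ and the diagram (\ref{comparison}).
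\end{lemma}

\begin{proof}
Locally $f^*z_i$ is a unit times $\prod_kw_k^{a_{ik}}$, with $a_{ik}\ge0$. The operator $\sum_ia_{ik}R_i-R'_k$ has its spectrum in $\NN$. So $f^*\L\subset\L'$, and $K^\bullet$ maps to $K'^\bullet$, compatibly with $F$ and with (\ref{comparison}).

Consider a form with values in $z^R\O(H_S)$. Suppose that its pull-back has a residue along $D'_{J'}$ with nonzero projection on $\bigcap_{k\in J'}\Ker R'_k$. The spectral component that contributes satisfies $\sum_ia_{ik}R_i=0$ for $k\in J'$, since the others vanish on $D'_{J'}$. As the $R_i$ are nonnegative, every $i$ with $a_{ik}>0$ for some $k\in J'$ belongs to $S$. Only the $dz_i/z_i$ with such indices acquire poles along the $D'_k$, $k\in J'$. So the original form has a term with at least $|J'|$ poles along divisors indexed by $S$. This shows that $W$ is respected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
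By \cite[\S6.2]{Del3}, there is a proper hypercovering $U_\bullet\to U$ with $U_\bullet=X_\bullet\setminus D_\bullet$, where the $X_a$ are smooth projective and the $D_a$ are simple normal crossing divisors. Cohomological descent holds for arbitrary sheaves, so $H^*(U,L)=H^*(U_\bullet,L)$.

Theorem \ref{T1} applies to the pull-back of $L$ on each $U_a$. By Lemma \ref{pullback}, the resulting bifiltered complexes and their comparison diagrams are cosimplicial. Give the total complex the diagonal weight filtration \cite[8.1.15]{Del3}. Its graded pieces are sums of shifts of the $R\Gamma(X_a,\Gr^W_{l+a}K^\bullet)_\U$, so \ref{formal} gives a mixed Hodge structure.

Any morphism of varieties lifts to suitable compactified hypercoverings, and any two choices are dominated by a third \cite[\S6.2 and \S8.2]{Del3}. A bijective morphism of mixed Hodge structures is an isomorphism. Independence of the choices and functoriality follow. For smooth quasi-projective $U$ one may take the constant hypercovering.
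\end{proof}

\section{Coefficients in a mixed Hodge module.}

From now on, $L$ is defined on the whole manifold.

\subsection{Twisting filtered differential complexes.}\label{twist}
We use Saito's filtered differential complexes \cite[\S\S2.2--2.4]{Sai1}. These are filtered complexes of $\O_X$-modules in which differentials and morphisms are differential operators whose part of order $a$ raises $F$ by $a$. The de Rham functor is an equivalence from the filtered derived category of $\D_X$-modules to that of such complexes. It commutes with proper direct images and with duality. A filtered differential graded $\Omega^\bullet_X$-module with $\Omega^1_X\wedge F^p\subset F^{p+1}$ is an example.

The sheaf $\O(L)$ of holomorphic sections of $L$ is flat over $\O_X$ \cite[\S2]{CD}. For a filtered differential complex $K$, put $K(L)=K\otimes_\O\O(L)$, with differential operators acting through the flat connection. Then $\Gr_FK(L)=\Gr_FK\otimes_\O\O(L)$. So $K\mapsto K(L)$ is a functor on the filtered derived category, with a natural map $K\otimes_\CC L\to K(L)$. As in \cite{Eys}, we put
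$$H^k_{(2)}(M)=\HH^k(X,\DR(\M)(L)).$$

Let $\pi:Y\to X$ be projective and $\F$ coherent on $Y$. Then
$$R^q\pi_*\F\otimes\O(L)\simeq R^q\pi_*(\F\otimes\O(\pi^*L))$$
\cite[\S2]{CD}. Indeed, local resolutions reduce this to the sheaves $\O(k)$ on a relative projective space, where the computation by Laurent series applies to Hilbert-valued functions. For $K$ bounded, with coherent terms and finite filtration, we deduce a filtered quasi-isomorphism
\begin{equation}\label{projection}
(R\pi_*K)(L)\simeq R\pi_*(K(\pi^*L)).
\end{equation}

\subsection{Local setting.}\label{hodgelocal}
Let $Y$ be a connected compact K\"ahler manifold of dimension $n$, with a simple normal crossing divisor $D=\bigcup D_i$. Let $V$ be a rational variation of Hodge structure of weight $w$ on $Y\setminus D$, with polarization $Q$ and quasi-unipotent local monodromy. Let $M_V$ be the pure Hodge module that extends it \cite[3.20, 3.21]{Sai2}. Let $\V$ be the Deligne extension whose residues have eigenvalues in $[0,1)$.

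In a chart where $D=\{z_1\cdots z_r=0\}$, we also write $V$ for the space of multivalued flat sections. Write the monodromies as $T_i^s\exp(-2\pi\sqrt{-1}N_i)$, with $T_i^s$ semisimple and $N_i$ nilpotent. They are trivial for $i>r$. For $m\in\QQ^n$, let $V_m$ be the subspace on which $T_i^s=\exp(-2\pi\sqrt{-1}m_i)$ for all $i$, and put $S(m)=\{i:m_i=0\}$. Germs of $\Omega_Y^\bullet(\log D)\otimes\V$ are series
$$\sum_{m\ge0}\sum_Iz^{m+N}v_{m,I}\frac{dz_I}{z_I},\qquad v_{m,I}\in V_m .$$
Put $N_I=\prod_{i\in I}N_i$ and $N^J=\sum_{j\in J}N_j$. The \emph{logarithmic intersection complex} $C$ is the subcomplex defined by
$$v_{m,I}\in N_{I\cap S(m)}V_m ,$$
with the filtration $F$ induced from $\Omega_Y^\bullet(\log D)\otimes\V$.

Write $W(N\,|\,V')$ for the monodromy filtration, centred at $0$, of a nilpotent operator $N$ on a space $V'$. Its terms are sums of subspaces $\Ker N^a\cap\Ran N^b$. Hence it is respected by every linear map that commutes with $N$. For $S\subset\{1,\dots,n\}$, let $\Pi(S,V)=\bigoplus_{I\subset S}N_IVe_I$, with differential $\sum_{i\in S}N_ie_i\wedge$.

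We use the following known results. Statements made for unipotent monodromy extend to our case by a local Kummer covering.

\begin{enumerate}
\item[(a)] \emph{Saito's filtration} \cite[\S3, in particular 3.10--3.12 and 3.20]{Sai2}. The inclusion $C\to\DR(\M_V)[-n]$ is a filtered quasi-isomorphism. Indeed, $F$ and the Kashiwara--Malgrange filtrations $\mathsf V_i$ along the $D_i$ are compatible, and $\partial_i:\Gr^a_{\mathsf V_i}\to\Gr^{a-1}_{\mathsf V_i}$ is a filtered isomorphism for $a<0$. So each Koszul factor $[\M_V\to\M_V]$ may be replaced by $[\mathsf V_i^0\to\mathsf V_i^{-1}]$, and the result is $C$.

\item[(b)] \emph{Normal form} \cite[\S2]{CK}. Let $F_0$ be the limit Hodge filtration on $V$. For the limit mixed Hodge structure, the $T_i^s$ are automorphisms and the $N_i$ are morphisms of type $(-1,-1)$. There is a convergent series $g=\sum_{m\ge0}z^mg_m$, with $g_0=1$ and $g_mV_{m'}\subset V_{m+m'}$, such that $F^p\V$ consists of the sections $z^Ng\sum z^mv_m$ with $v_m\in F_0^p$. The coefficient $g_m$ commutes with $N_i$ for $i\in S(m)$.

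\item[(c)] \emph{Descent and purity} (\cite[\S1]{CKS2}, \cite[\S2 and \S4]{KK}). For all $I$ and $J$, the space $V'=N_IV$ with the operators $N_j$, $j\in J$, underlies a polarized nilpotent orbit. Then $\Pi(J,V')$ is a complex of mixed Hodge structures. Up to an overall shift, its weight filtration is
$$W_l=\bigoplus_{I'\subset J}\big(N_{I'}V'\cap W_{l-2|I'|}(N^J|V')\big)e_{I'},$$
and its $k$-th cohomology has weights $l\le k$. For $J\neq\emptyset$ this cohomology vanishes when $k\ge|J|$. Hence $W_{|J|-1}\Pi(J,V')\to\Pi(J,V')$ is a quasi-isomorphism.

\item[(d)] \emph{Norm estimate} \cite[Theorem 5.21]{CKS1}. Put $y_i=-\log|z_i|$ for $i\le r$, and $y_{r+1}=1$. Put $[k]=\{1,\dots,k\}$ and $t_k=y_k/y_{k+1}$. On the sector $y_1\ge\dots\ge y_r\ge1$, a vector $v\in\bigcap_kW_{l_k}(N^{[k]}|V)$ satisfies $|z^Nv|^2\le\mathrm{const}\cdot\prod t_k^{l_k}$ for the Hodge metric.

\item[(e)] \emph{The $L^2$ Poincar\'e lemma} (\cite{CKS2}, \cite{KK}). The complex $\A^\bullet$ of square integrable $V$-valued forms is isomorphic, in the derived category of sheaves, to the intersection complex of $V$ shifted to begin in degree $0$. The isomorphism is the natural one on $Y\setminus D$.
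\end{enumerate}

A \emph{chain} $\sigma$ is a set of nonempty sets of indices of components of $D$ which is totally ordered by inclusion. The empty chain is allowed. For $I\subset S$, put
$$P_\sigma(S,I)=N_IV\cap\bigcap_{J\in\sigma,\ J\subset S}W_{|J|-1-2|I\cap J|}\big(N^J\,|\,N_{I\setminus J}V\big).$$
These spaces decrease when $S$, $I$ or $\sigma$ increases. They are stable under every operator that commutes with the $N_i$, $i\in S$. For $i\in S\setminus I$, the operator $N_i$ maps $P_\sigma(S,I)$ to $P_\sigma(S,I\cup\{i\})$. To see this, use (c) for the sets $J$ that contain $i$, and the functoriality of the monodromy filtration for the others. So the $P_\sigma(S,I)$ form a subcomplex $\Pi_\sigma(S,V)$ of $\Pi(S,V)$.

Let $C_\sigma\subset C$ be defined by
$$v_{m,I}\in P_\sigma(S(m),I\cap S(m)).$$
By monotonicity, this can be restated as follows. For all $I\subset S$, take the residue along $D_I$, restrict it to $D_S$, and project to the part of $\V|_{D_S}$ on which the residues of $\nabla$ along the $D_i$, $i\in S$, are nilpotent. The result must take its values in the subbundle $P_\sigma(S,I)$ built from these residues. This description is independent of the chart. So $C_\sigma$ is a globally defined complex of coherent sheaves, stable under wedge product with holomorphic forms.

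\begin{lemma}\label{linear}
The inclusion $\Pi_\sigma(S,V)\to\Pi(S,V)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
We may assume that all members of $\sigma$ lie in $S$. We argue by induction on the length of $\sigma$, for all polarized nilpotent orbits at once. The empty chain is trivial. Let $J$ be the largest member of $\sigma$, and filter both complexes by $|I\setminus J|$. The graded pieces are sums of inclusions $\Pi_\sigma(J,V')\to\Pi(J,V')$, where $V'=N_{I'}V$ and $I'\subset S\setminus J$. By (c), it suffices to treat these.

Put $\sigma'=\sigma\setminus\{J\}$. The terms of $\Pi_{\sigma'}(J,V')$ are built from kernels and images of morphisms of mixed Hodge structures. So $\Pi_{\sigma'}(J,V')\to\Pi(J,V')$ is a morphism of complexes of mixed Hodge structures. By induction it is a quasi-isomorphism. It remains one after applying the exact functor $W_{|J|-1}$. Since $W_{|J|-1}\Pi_{\sigma'}(J,V')=\Pi_\sigma(J,V')$, the last assertion of (c) concludes the proof.
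\end{proof}

\begin{lemma}\label{truncation}
The inclusion $C_\sigma\to C$ is a filtered quasi-isomorphism.
\end{lemma}

\begin{proof}
We work with stalks at the centre of a chart. Since $S(m+m')=S(m)\cap S(m')$, the commutation property in (b) shows that $g$ and $g^{-1}$ preserve $C$ and $C_\sigma$. After conjugating by $g$, the filtration $F$ is the one defined coefficientwise by $F_0$. The differential of $\Gr_F(C/C_\sigma)$ is then $\O$-linear, and equals $\sum N_i\frac{dz_i}{z_i}\wedge$ plus terms that increase $|m|=\sum m_i$.

Filter by $|m|$. In the associated graded complex, the part of exponent $m$ is the Koszul complex of the $N_i$, $i\notin S(m)$, acting on the $V_m$-component of
$$\Gr_{F_0}\big(\Pi(S(m),V)/\Pi_\sigma(S(m),V)\big).$$
The quotient $\Pi/\Pi_\sigma$ is a complex of mixed Hodge structures for the limit structure, and it is acyclic by Lemma \ref{linear}. So its $\Gr_{F_0}$ is acyclic, and so is the Koszul complex.

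The terms of $\Gr_F(C/C_\sigma)$ are finitely generated over the local ring, and the filtration by $|m|$ defines their adic topology. The completed complex is therefore acyclic. By faithful flatness, so is $\Gr_F(C/C_\sigma)$.
\end{proof}

\subsection{Comparison with square integrable forms.}
Let $s_i$ be the canonical section of $\O(D_i)$, with a metric such that $|s_i|\le e^{-1}$. Put $x_i=\log(-\log|s_i|)$, and add an index $0$ with $x_0=0$. Fix a smooth function $\chi:\RR\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For a nonempty set $J$ of indices of components, put
$$\chi_J=\prod_{j\in J,\ k\notin J}\chi(x_j-x_k),$$
where $k=0$ is included. The forms $d\chi_J$ are bounded for the Poincar\'e metric, and $\chi_J\chi_{J'}=0$ unless $J$ and $J'$ are nested.

\begin{lemma}\label{L2}
Local sections of $C_\tau$ are square integrable on the set where $\chi_J<1$ for all $J\notin\tau$.
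\end{lemma}

\begin{proof}
By symmetry we may work on the sector of (d). There the volume form is comparable to $\prod t_k^{-k}\,dt_k/t_k$ times a measure of finite mass in the other variables. The factor $dz_I/z_I$ contributes $\prod t_k^{2|I\cap[k]|}$ to the squared norm. If $[k]\notin\tau$, then $t_k$ is bounded on the set considered.

Group the terms of a section according to $I$ and to $S=S(m)\cap[r]$. Let $k_0$ be the largest $k\ge0$ with $[k]\subset S$. For $k\le k_0$ with $[k]\in\tau$, the coefficients lie in $W_{k-1-2|I\cap[k]|}(N^{[k]}|V)$. By (d), the variable $t_k$ then contributes at most $\int_1^\infty t_k^{-1}\,dt_k/t_k$.

If $k_0<r$, the group of terms is divisible by a positive power of $z_{k_0+1}$. This gives a factor $\exp(-c\,t_{k_0+1}\cdots t_r)$ with $c>0$, which makes all powers of the $t_k$, $k>k_0$, integrable.
\end{proof}

Let $B^\bullet$ be the cellular cochain complex of the union of the faces $[0,1]^\sigma$, for $\sigma$ a chain, in the cube with coordinates $\lambda_J$. This union is star-shaped, so $\CC\to B^\bullet$ is a quasi-isomorphism. A basis of $B^\bullet$ is given by the forms
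$$e_{\sigma,\tau}=\prod_{J\in\tau}\lambda_J\ \prod_{J\notin\sigma}(1-\lambda_J)\bigwedge_{J\in\sigma\setminus\tau}d\lambda_J,\qquad\tau\subset\sigma,\quad\sigma\text{ a chain}.$$
The differential does not enlarge $\tau$. Hence
$$\check C=\bigoplus_{\tau\subset\sigma}e_{\sigma,\tau}\otimes C_\tau$$
is a subcomplex of $B^\bullet\otimes C$. We filter it by the filtration $F$ of the second factor. By Lemma \ref{truncation}, the maps $\check C\to B^\bullet\otimes C\leftarrow C$ are filtered quasi-isomorphisms. By (a), $\check C\simeq\DR(\M_V)[-n]$ as filtered differential complexes.

Substitute $\chi_J$ for $\lambda_J$. Where $e_{\sigma,\tau}$ does not vanish after this substitution, we have $\chi_J<1$ for all $J\notin\tau$. So Lemma \ref{L2} gives a filtered $\Omega^\bullet_Y$-linear morphism of complexes $\varphi:\check C\to\A^\bullet$. On $Y\setminus D$ it represents the natural quasi-isomorphism. For a Hilbert local system $L$ on $Y$, multiplication gives a filtered morphism $\varphi_L:\check C(L)\to\A_L^\bullet$.

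\begin{lemma}\label{retraction}
There is a filtered morphism $\rho_L$ from $\A_L^\bullet$ to a filtered complex of sheaves such that $\rho_L\varphi_L$ is a filtered quasi-isomorphism.
\end{lemma}

\begin{proof}
\emph{1) The untwisted case.} The currents $\Db^{0,\bullet}$ resolve $\O_Y$ by left $\D_Y$-modules. Embed this complex quasi-isomorphically in a bounded below complex $\I$ of injective $\D_Y$-modules. These modules are also injective over $\O_Y$. Put
$$\check C^\vee=\Hom_{\Omega^\bullet}(\check C,\Omega^\bullet_Y\otimes\I),$$
and let $F^p\check C^\vee$ consist of the maps that send each $F^a\check C$ into $\Omega_Y^{\ge a+p-w}\otimes\I$. Taking the component in $\Omega^n_Y$ identifies $\check C^\vee$ with $\Hom_\O(\check C,\Omega^n_Y\otimes\I)[-n]$. Up to shifts, this is Saito's dual of the filtered differential complex $\check C$ \cite[\S2.4]{Sai1}, and
$$\Gr^p_F\check C^\vee=\Hom_\O(\Gr_F^{n+w-p}\check C,\Omega_Y^n\otimes\I)[-n].$$

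For $u$ in $\A^\bullet$ and $c$ in $\check C$, the form $Q(u\wedge\varphi c)$ is locally integrable, so it defines a current on $Y$. The Leibniz rule holds across $D$, because completeness provides cut-off functions whose gradients tend uniformly to $0$. We obtain a filtered $\Omega^\bullet_Y$-linear morphism of complexes $\rho:\A^\bullet\to\check C^\vee$.

Under Saito's equivalence, $\rho\varphi$ is a morphism from $(\M_V,F)$ to its filtered dual, suitably Tate twisted. The polarization of $M_V$ is a filtered isomorphism between these two objects. On $Y\setminus D$, both morphisms are induced by $Q$, so they agree there up to a nonzero constant. As $\M_V$ has no nonzero submodule supported in $D$, they agree everywhere up to that constant. Hence $\rho\varphi$ is a filtered quasi-isomorphism.

\smallskip
\emph{2) The twisted case.} The complexes $\I\otimes\O(L)$ and $\Db^{0,\bullet}(L)$ both resolve $\O(L)$. Let $\I_L$ be an injective resolution of their amalgamated sum over $\Db^{0,\bullet}\otimes\O(L)$. The same formula as above defines
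$$\rho_L:\A^\bullet_L\to\Hom_{\Omega^\bullet}(\check C,\Omega_Y^\bullet\otimes\I_L),$$
and $\rho_L\varphi_L$ is the composite
$$\check C(L)\xrightarrow{(\rho\varphi)(L)}\check C^\vee(L)\longrightarrow\Hom_{\Omega^\bullet}(\check C,\Omega_Y^\bullet\otimes\I_L).$$
The first arrow is a filtered quasi-isomorphism by 1). On graded pieces, the second one is
$$R\Hom_\O(\F,\Omega^n_Y)\otimes\O(L)\to R\Hom_\O(\F,\Omega^n_Y\otimes\O(L))$$
for a bounded complex $\F$ of coherent sheaves. Local free resolutions and the flatness of $\O(L)$ show that it is a quasi-isomorphism.
\end{proof}

\begin{lemma}\label{amplify}
The map $\A^\bullet\otimes_\CC L\to\A_L^\bullet$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Let $O$ be a small ball around $y\in Y$. By (e) and fineness, $H^k(\A^\bullet(O))$ is the stalk at $y$ of the cohomology sheaf, and it has finite dimension. Let $a_1,\dots,a_b$ be cocycles representing a basis. The map $(c,v)\mapsto\sum c_ia_i+\nabla v$ is a continuous surjection from the Fr\'echet space $\CC^b\oplus\A^{k-1}(O)$ onto the Fr\'echet space of cocycles. So it is open.

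Given a compact neighbourhood $Z$ of $y$ in $O$, there are therefore a compact set $Z'\supset Z$ and a constant $\kappa$ with the following property. Every cocycle $u$ can be written on $Z$ as $\sum c_ia_i+\nabla v$, with
$$|c|^2+\|v\|_Z^2+\|\nabla v\|^2_Z\le\kappa\|u\|^2_{Z'} .$$
Apply this to the coordinates of an $L$-valued cocycle in a flat orthonormal basis, and sum. This proves surjectivity on cohomology stalks. Injectivity is checked coordinate by coordinate.
\end{proof}

\begin{proposition}\label{ncd}
Theorem \ref{T3} holds for $M_V$ on $Y$. Moreover $\DR(\M_V)\otimes_\CC L\to\DR(\M_V)(L)$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
A morphism between intersection complexes is determined by its restriction to $Y\setminus D$. So $\varphi$ is the isomorphism of (e), and it respects the real structures. By Lemma \ref{amplify}, the composite
$$\check C\otimes_\CC L\to\check C(L)\xrightarrow{\varphi_L}\A_L^\bullet$$
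is a quasi-isomorphism. By Lemma \ref{retraction}, $\varphi_L$ is injective on cohomology sheaves. Hence both arrows are quasi-isomorphisms. In particular $H^k(A^\bullet)$ has finite dimension and finite localisation.

By Lemma \ref{retraction}, each map $\HH^k(Y,F^p\check C(L))\to H^k(F^pA^\bullet)$ has a left inverse, and these left inverses are compatible as $p$ varies. By Lemma \ref{harmonic}, $H^k(F^pA^\bullet)$ injects into $H^k(A^\bullet)$. So $\HH^k(Y,F^p\check C(L))$ injects into $\HH^k(Y,\check C(L))$, which is the degeneration over $\N$. The left inverses also show that the isomorphism $\HH^k(Y,\check C(L))\simeq H^k(A^\bullet)$ identifies the two filtrations $F$. Lemma \ref{harmonic} now gives purity and the Hodge types.
\end{proof}

\subsection{Global setting.}
\begin{proof}[Proof of Theorem \ref{T3}]
\emph{1) Pure modules.} We argue by induction on the dimension $d$ of the support. We may assume that $M$, of weight $l$, has strict support $Z$. Choose a projective resolution $\pi:Y\to Z\subset X$ on which the generic variation $V$ of $M$ is defined outside a simple normal crossing divisor. The manifold $Y$ is compact and K\"ahler.

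By Saito's direct image theorem \cite[5.3.1]{Sai1}, the filtered complex $\pi_+\M_V$ is strict, its cohomology modules $M^i$ are polarizable of weight $l+i$, and relative hard Lefschetz holds. Deligne's criterion then gives
$$\pi_+(\M_V,F)\simeq\bigoplus_i(\M^i,F)[-i]$$
in the filtered derived category, compatibly with truncations. Moreover $M^0=M\oplus M'$ as Hodge modules, and the supports of $M'$ and of the $M^i$, $i\ne0$, have dimension less than $d$.

By (\ref{projection}), $\DR(\M)(L)$ is a filtered direct summand of $R\pi_*(\DR(\M_V)(\pi^*L))$. So two conclusions of Proposition \ref{ncd} pass to $M$: the degeneration over $\N$, and the quasi-isomorphism $\DR(\M)\otimes_\CC L\to\DR(\M)(L)$. The latter gives $H^k_{(2)}(M)\simeq\HH^k(X,P\otimes L)$.

It remains to prove purity. The module $H=H^k_{(2)}(M_V)_\U$, formed with $\pi^*L$, is pure of weight $k+l$. The truncations of $\pi_+\M_V$ define a filtration on $H$. This filtration is real, because it is the perverse Leray filtration. By the splitting above, its graded pieces, with the induced $F$ and conjugation, are the $H^{k-i}_{(2)}(M^i)_\U$. For $i\ne0$ they are pure of weight $k+l$ by induction.

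The pieces with $i<0$ are thus successive Hodge substructures, and we can divide by them. The pieces with $i>0$ are successive Hodge quotients, and we can pass to the kernels. What remains is $H^k_{(2)}(M^0)_\U$, which is therefore a pure subquotient of $H$. Its direct summand $H^k_{(2)}(M)_\U$ is pure as well. This proves 1), and 3) follows from the corresponding statement for $H$.

\smallskip
\emph{2) Mixed modules.} The quasi-isomorphism $P\otimes L\simeq\DR(\M)(L)$ follows from the pure case by the five lemma. It holds for all $W_aM/W_bM$, compatibly with the exact sequences between them. Since these exact sequences are defined over $\QQ$, the weight spectral sequence and its abutment have a real structure.

The support is compact, so the complexes $\Gr^p_F\DR(\Gr^W_l\M)$ are acyclic for $p\ll0$. We may therefore replace $\DR(\M)$ by some $F^{p_0}\DR(\M)$ and assume that $F$ is finite. By flatness of $\O(L)$, the filtered complex $\Gr^W_l(\DR(\M)(L))$ is $\DR(\Gr^W_l\M)(L)$. By 1), the hypotheses of \ref{formal} hold for $R\Gamma(X,\DR(\M)(L))_\U$. This proves 2).
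\end{proof}

\section{Examples.}

\subsection{Open curves.}
Let $U$ be a curve of genus $g$ with $s\ge1$ punctures. Let $p$ be a connected covering with $G$ infinite, and let $n_i\in\NN\cup\{\infty\}$ be the order in $G$ of the loop around the $i$-th puncture. Then $H^1(U,L_p)_\U$ has dimension $2g-2+s$.

The module $H^0(X,j_*L_p)$ vanishes, so by duality $H^2(X,j_*L_p)_\U=0$. The invariants at the $i$-th puncture have dimension $1/n_i$. Theorem \ref{T1} gives
$$h^{1,1}=\sum_i\frac1{n_i},\qquad h^{1,0}=h^{0,1}=g-1+\frac12\sum_i\Big(1-\frac1{n_i}\Big).$$
For the universal covering of $\CC\setminus\{0,1\}$ we find $h^{1,0}=h^{0,1}=1/2$ and $h^{1,1}=0$, in agreement with Corollary \ref{C1}. By contrast, the ordinary $H^1$ of this curve is of type $(1,1)$.

\subsection{The localisation cannot be omitted.}\label{elliptic}
Let $X$ be an elliptic curve and $p$ its universal covering. There is no nonzero square integrable holomorphic $1$-form on $\CC$, so $F^1H^1(X,L_p)=0$.

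On the other hand, the cohomology of $L_p$ is computed by the Koszul complex of $(a-1,b-1)$ on $L^2(S^1\times S^1)$, where $a$ and $b$ are the coordinates. The function $u=(|a-1|+|b-1|)^{-1}$ is not square integrable. Hence $((a-1)u,(b-1)u)$ is a cocycle which is not a coboundary, and $H^1(X,L_p)\ne0=F^1\oplus\bar F^1$. So over $\N$ the Hodge spectral sequence degenerates, by Theorem \ref{T3}, but there is no Hodge decomposition.

\end{document}
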